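\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cat}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\check{\mathcal{R}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ang}[1]{\left\langle #1\right\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{Lem}[theo]{Lemma}
\newtheorem{Prop}[theo]{Proposition}
\newtheorem{Cor}[theo]{Corollary}
\newtheorem{axiom}{Axiom}
\theoremstyle{definition}
\newtheorem{Def}[theo]{Definition}
\newtheorem{rmq}[theo]{Remark}
\newtheorem{Exem}[theo]{Example}

\begin{document}
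\title[Stretch factors and quantum representations]{Stretch factors bound the eigenvalues of quantum representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the eigenvalues of a mapping class in a Witten--Reshetikhin--Turaev representation by an explicit power of its stretch factor. The bound holds in every genus, for every simple Lie algebra and at each individual root of unity. Its exponent is linear in the level and in the genus. The proof uses the universal invariant of an unrolled quantum group to show that invariants of graphs drawn on a fixed surface grow polynomially with their length. For an arbitrary modular category we give a second bound, whose exponent is the length of the Hodge structure on conformal blocks, and we show that this bound is sharp.
\end{abstract}

\maketitle

MSC: 57K16, 57K20, 17B37.

Key words: Quantum representation, stretch factor, unrolled quantum group, universal invariant, variation of Hodge structure.

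\section{Introduction}

A modular category gives a projective representation $\rho$ of the mapping class group of each colored surface (see \cite{Tu}). In \cite{AMU}, Andersen, Masbaum and Ueno asked how these representations reflect the Nielsen--Thurston classification, and in particular the stretch factor $\lambda(f)$ of a pseudo-Anosov class $f$. For the four-holed sphere they obtained $\lambda(f)$ as a limit of moduli of eigenvalues of $\rho(f)$ at non-unitary roots of unity. Similar limits are known for the one-holed torus \cite{Sa} and for some classes on holed spheres \cite{EJ}. These results all use representations of bounded dimension which converge to homological ones. No such limit is available for closed surfaces of genus at least two. There the dimension grows with the level, and even the question of infinite order is hard (see \cite{De}).

In this paper we settle the upper half of the comparison between eigenvalues and stretch factors: we determine how large an eigenvalue can be at a given level, in any genus. For a projective transformation represented by a matrix whose eigenvalues have largest and smallest moduli $\mu_{\max}$ and $\mu_{\min}$, put
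\[
\sr=(\mu_{\max}/\mu_{\min})^{1/2}.
\]
If the matrix preserves a non-degenerate Hermitian form, possibly indefinite, then $\sr$ is its spectral radius. For any mapping class $f$, let $\lambda(f)$ be the largest stretch factor of its pseudo-Anosov pieces, with $\lambda(f)=1$ if there is none.

Our first bound applies to modular categories satisfying two axioms. Roughly, they say:
\begin{enumerate}
\item[Axiom] \ref{A1}: there is a ribbon category of weight modules over an unrolled quantum group whose positive and negative parts vanish in degrees greater than some $N$.
\item[Axiom] \ref{A2}: the modular category is a quotient of this ribbon category.
\end{enumerate}
They hold for the quantum group of a simple Lie algebra at a root of unity, with $N=\sum_{\beta>0}(\ell_\beta-1)\hgt(\beta)$; see Example \ref{ex}. For $\mathfrak{sl}_2$, when $q^2$ has order $r$, this gives $N=r-1$.

The first main result (Theorems \ref{T:main} and \ref{T:half}) says that on a closed surface of genus $g$ every mapping class satisfies
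\begin{equation}\label{E:intro1}
\sr\rho(f)\le\lambda(f)^{2gN}.
\end{equation}
With $n\ge1$ colored points, $2g$ is replaced by $2g+n-1$. For the $SO(3)$ representations at a prime $r\ge5$ the exponent improves to $g(r-1)$. There is no multiplicative constant, and the same bound holds for all Galois conjugates.

The nearest earlier estimate is asymptotic and concerns $\mathfrak{sl}_2$ at the single root $e^{2\pi i/r}$. Detcherry and Kalfagianni \cite{DK} bounded the growth rate of the Turaev--Viro invariants at this root by a universal constant, of order $10^{10}$, times the simplicial volume. Kojima and McShane \cite{KM} bounded the volume of a mapping torus by $3\pi(2g-2)\log\lambda(f)$. Our estimates replace the resulting constant by $8\pi g$, and by $4\pi g$ along primes (Corollary \ref{C:TV}).

The second main result (Theorem \ref{T:Hodge}) holds for every complex modular category. Godfard \cite{Go1,Go2} showed that conformal blocks carry a polarized complex variation of Hodge structure. If its Hodge degrees lie in an interval of length $w$, we prove that
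\begin{equation}\label{E:intro2}
\sr\rho(f)\le\lambda(f)^{w},
\end{equation}
and that for no $w$ can this exponent be lowered.

These are upper bounds. We do not prove the conjecture of \cite{AMU} that pseudo-Anosov classes have infinite order at all large levels, and we do not recover $\lambda(f)$ from the eigenvalues in general. Nor do we claim that the explicit exponent in \eqref{E:intro1} is optimal, although its linear growth in the level is necessary.

The paper is organized as follows. Section \ref{S:ax} contains the axioms and the examples. In Section \ref{S:graphs} we prove the polynomial bound for graphs on a surface, and in Section \ref{S:reps} we apply it to quantum representations. Section \ref{S:Hodge} contains the proof of \eqref{E:intro2}. In Section \ref{S:rel} we compare our bounds with earlier ones.

\section{Nilpotent unrolled quantum groups}\label{S:ax}
In this section we list the properties of quantum groups that we use.

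\subsection{Weight modules}
Let $\Lambda$ be a real vector space with a symmetric bilinear form $(\,,)$, and let $\alpha_1,\ldots,\alpha_s\in\Lambda$. Fix a real number $\vartheta$ and write $q^x=e^{i\vartheta x}$. We assume that $q_i=q^{(\alpha_i,\alpha_i)/2}$ satisfies $q_i^2\ne1$.

A \emph{weight module} is a finite dimensional $\Lambda$-graded complex vector space with operators $E_i$ and $F_i$, of degrees $\alpha_i$ and $-\alpha_i$, such that
\begin{equation}\label{E:EF}
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\end{equation}
where $K_i$ acts on vectors of weight $\mu$ by $q^{(\alpha_i,\mu)}$. Tensor products and duals are defined by
\begin{equation}\label{E:cop}
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i,
\end{equation}
and by the antipode $E_i\mapsto-E_iK_i^{-1}$, $F_i\mapsto-K_iF_i$. We call the $E_i$ and $F_i$ \emph{letters}, and their products \emph{words}. Let $\HH$ be the operator which multiplies a tensor of weights $(\mu,\nu)$ by $q^{(\mu,\nu)}$.

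\begin{axiom}\label{A1}
There are a ribbon category $\T$, whose objects are weight modules and whose morphisms are module maps, and an integer $N$, such that:
\begin{enumerate}
\item the pivot acts on vectors of weight $\mu$ by $q^{(\kappa,\mu)}$, for a fixed $\kappa\in\Lambda$;
\item the braiding is the flip composed with $\HH\RR$, where $\RR$ and $\RR^{-1}$ are fixed finite linear combinations of elements $x\otimes y$, with $x$ a word in the $E_i$ and $y$ a word in the $F_i$;
\item any word of length greater than $N$ in the $E_i$ alone, or in the $F_i$ alone, acts by zero on every object.
\end{enumerate}
\end{axiom}

We write $\ang{L}\in\C$ for the Reshetikhin--Turaev invariant of a closed $\T$-colored ribbon graph $L\subset S^3$.

\subsection{Modular quotients}
\begin{axiom}\label{A2}
There are a semisimple modular category $\cat$ and a linear ribbon functor $\T\to\cat$ which is full and essentially surjective.
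\end{axiom}
So every $\cat$-colored graph lifts to a $\T$-colored graph with the same invariant.

\begin{Exem}\label{ex}
Let $\g$ be a simple Lie algebra and let $q$ be a root of unity. For a root $\beta$, let $\ell_\beta$ be the order of $q^{(\beta,\beta)}$. If $\g\ne\mathfrak{sl}_2$, assume that $\ell_\beta>3$ for all $\beta$. Let $\T$ be the category of tilting modules for Lusztig's quantum group, or its subcategory of modules with weights in the root lattice. The subalgebra generated by the $E_i$ has a Poincar\'e--Birkhoff--Witt basis in which the root vector of $\beta$ has exponent less than $\ell_\beta$. The same is true for the $F_i$, and the quasi $R$-matrix lies in the tensor product of these two subalgebras (see \cite{Lu,Saw}). Hence Axiom \ref{A1} holds with
\[
N=\sum_{\beta>0}(\ell_\beta-1)\hgt(\beta).
\]
Axiom \ref{A2} holds whenever the quotient of $\T$ by negligible morphisms is modular. This covers the usual Witten--Reshetikhin--Turaev theories and all their Galois conjugates. For $\mathfrak{sl}_2$ with $q^2$ of order $r$ we have $N=r-1$. The root lattice version at odd $r$ is the $SO(3)$ theory of \cite{BHMV}.
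\end{Exem}

\section{Invariants of graphs on a surface}\label{S:graphs}
This section uses only Axiom \ref{A1}. We show that the invariant of a graph drawn on a fixed surface is bounded by a polynomial in the length of the graph.

\subsection{The universal invariant}
A \emph{phase} is an operator on $W_1\otimes\cdots\otimes W_b$, defined for all objects $W_j$, which multiplies a tensor of weights $(\mu_1,\ldots,\mu_b)$ by a number of modulus one depending only on $(\mu_1,\ldots,\mu_b)$. Examples are $\HH$, the $K_i$ and the pivot. Products of phases are phases. If $\Phi$ is a phase and $m$ is a tensor product of words, then $m\Phi=\Phi'm$, where $\Phi'$ is the phase obtained from $\Phi$ by translating the weights.

Let $T$ be an oriented framed tangle made of $b$ arcs with all their ends on the bottom line. Let $L$ be a closed $\T$-colored graph in the complement of $T$. Color the arcs by $W_1,\ldots,W_b$. The invariant of $T\cup L$ is then a linear form on the tensor product of the $W_j$ and $W_j^*$, taken in some order. Using the usual pairings of vector spaces, we regard it as an endomorphism $J$ of $W_1\otimes\cdots\otimes W_b$.

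The next lemma is a form of the description of the universal invariant of an unrolled quantum group in \cite[Theorem 5.3]{GHP}. We include the proof, since we need to keep track of lengths and we allow roots of unity of any order.

\begin{Lem}\label{L:univ}
There is a finite expression, independent of the $W_j$,
\begin{equation}\label{E:J}
J=\sum_a c_a\,\Phi_a\,(m_{a,1}\otimes\cdots\otimes m_{a,b}),
\end{equation}
where the $c_a$ are scalars, the $\Phi_a$ are phases and each $m_{a,j}$ is a word of length at most $2N$.
\end{Lem}
\begin{proof}
Choose a diagram of $T\cup L$. Expand $\RR^{\pm1}$ at each crossing, and expand the colors of the edges of $L$ in bases of weight vectors. This gives a finite sum.

In each term, the arcs of $T$ carry letters, pivots, factors $K_i^{\pm1}$ coming from the antipode, and factors $\HH^{\pm1}$. The weight at any point of the $j$th arc differs from $\mu_j$ by a constant, and the weights on $L$ are fixed. So all factors other than the letters combine into one phase, which we move to the left.

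By \eqref{E:EF}, each word is a linear combination of products of a phase, a word in the $E_i$ and a word in the $F_i$. By Axiom \ref{A1}(3), we may discard the terms in which one of these two words is longer than $N$.
\end{proof}

Call the largest total length of $m_{a,1},\ldots,m_{a,b}$ the \emph{degree} of the expression \eqref{E:J}. It is at most $2Nb$.

\subsection{Polynomial growth}
Let $S\subset S^3$ be a compact connected oriented surface with non-empty boundary. Present it as a disc $D$ with $b$ bands, so that $b$ is its first Betti number. Let $L$ be a closed $\T$-colored graph disjoint from $S$. After an isotopy, $D$ is a rectangle in the plane of projection, the bands are attached to its upper side, and nothing passes over or under $D$. The cores of the bands, framed by $S$, form a tangle $T$ as above.

\begin{Def}
A \emph{graph on $S$} is a closed $\T$-colored ribbon graph $\Gamma$ embedded in $S$ and framed by $S$. We always assume that its coupons lie in $D$ and that it meets each band in arcs parallel to the core. Its \emph{length} $|\Gamma|$ is one plus the total number of these arcs. Two graphs have the same \emph{type} if they are isomorphic as abstract colored ribbon graphs.
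\end{Def}

\begin{Prop}\label{P:poly}
Suppose that the invariant of $T\cup L$ has an expression \eqref{E:J} of degree $d$. For each type there is a constant $C$ such that every graph $\Gamma$ on $S$ of this type satisfies
\[
|\ang{L\cup\Gamma}|\le C\,|\Gamma|^{d}.
\]
In particular, this holds with $d=2Nb$.
\end{Prop}
\begin{proof}
Fix bases of weight vectors in the colors of the edges, and use the dual bases in the dual modules. In what follows, constants depend only on $S$, $L$ and the type.

Suppose that $k_j$ strands of $\Gamma$ run along the $j$th band. Let $W_j$ be the tensor product of their colors, dualized according to their orientations. By cabling, $\ang{L\cup\Gamma}$ is the contraction of $J$ with the tensor of the planar graph $\Gamma\cap D$.

Take one term of \eqref{E:J}. By \eqref{E:cop}, a letter acts on $W_j$ as a sum of $k_j$ operators. Each of them is this letter acting on one strand, multiplied by a diagonal operator with entries of modulus one. So our term is a sum of at most $|\Gamma|^d$ operators. Each of these places at most $d$ letters on the strands, and then applies a diagonal operator with entries of modulus one. It remains to bound the contraction of one such operator with $\Gamma\cap D$ by a constant.

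Write this contraction as a state sum in the chosen bases. The graph $\Gamma\cap D$ has no crossing, so it is made of cups, caps and coupons. Cups and caps have diagonal matrices with entries of modulus one, by Axiom \ref{A1}(1). Hence, in a non-zero state, the basis index is constant along each edge of $\Gamma$, except where the edge carries a letter. If $\Gamma$ has $e$ edges, the letters cut them into at most $e+d$ segments. So the number of non-zero states is bounded by a constant.

The weight of a state is a product of one matrix entry for each coupon, at most $d$ matrix entries of letters acting on the fixed colors or their duals, and numbers of modulus one. It is therefore also bounded by a constant.
\end{proof}

\section{Bounds for quantum representations}\label{S:reps}
We now assume both axioms, and we apply Proposition \ref{P:poly} to the images of a graph under the powers of a mapping class.

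\subsection{Graph operators}
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$ with $n\ge0$ framed points colored by simple objects of $\cat$. Let $S$ be obtained from $\Sigma$ by removing a disc around each point, or one disc if $n=0$. Thus
\[
b=2g\quad\text{if }n=0,\qquad b=2g+n-1\quad\text{if }n\ge1.
\]
Let $V$ be the vector space which the TQFT of $\cat$ assigns to $\Sigma$. We assume that $V\ne0$. Let $\rho$ be the projective representation on $V$ of the group of mapping classes fixing the framed points. The group $\Mod(S)$ of mapping classes fixing $\partial S$ maps onto this group.

We use the following standard properties of the TQFT (see \cite[Chapter IV]{Tu}). Embed $\Sigma$ in $S^3$ as the standard Heegaard surface. Then $V$ and $V^*$ are spanned by colored graphs in the two handlebodies, ending at the marked points. Up to a fixed non-zero factor, their pairing is the invariant of the union of the two graphs.

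A graph $\Gamma$ on $S$, together with vertical lines over the marked points, defines an operator $Z(\Gamma)\in\End(V)$. For $f\in\Mod(S)$ we have
\begin{equation}\label{E:equiv}
\rho(f)Z(\Gamma)\rho(f)^{-1}=Z(f(\Gamma)).
\end{equation}
Every linear form on $\End(V)$ is a combination of forms $A\mapsto v^*(Av)$, with $v$ and $v^*$ represented by graphs. On the operators $Z(\Gamma)$, such a form is a constant multiple of
\begin{equation}\label{E:form}
\Gamma\mapsto\ang{L\cup\Gamma}
\end{equation}
for a fixed graph $L$ disjoint from $S$.

The following lemma is well known.
\begin{Lem}\label{L:span}
The operators $Z(\Gamma)$ span $\End(V)$.
\end{Lem}
\begin{proof}
Let $v$ and $v^*$ be represented by graphs. The operator $v\otimes v^*$ is a non-zero multiple of the operator of the connected sum of the two handlebodies. This cobordism is obtained from $\Sigma\times[0,1]$ by surgery on $g$ curves, and we may replace the surgery by the Kirby color. So $\End(V)$ is spanned by the operators of graphs in $\Sigma\times[0,1]$ with ends at the marked points.

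Consider a marked point with simple color $c$. By modularity, two parallel strands colored by $c$ and $c^*$ and encircled by the Kirby color equal a non-zero multiple of a cap followed by a cup. Read backwards, this relation replaces the two ends of the graph at our point by a vertical line which is linked with the rest of the graph but not attached to it. So we may assume that the graph consists of the vertical lines and a closed graph in $S\times[0,1]$. Project the latter to $S$, regard each crossing as a coupon, and lift the colors to $\T$.
\end{proof}

\begin{Lem}\label{L:length}
For every $f\in\Mod(S)$ and every graph $\Gamma$ on $S$, the graphs $f^m(\Gamma)$ can be positioned so that
\[
\limsup_{m\to\infty}|f^m(\Gamma)|^{1/m}\le\lambda(f).
\]
\end{Lem}
\begin{proof}
Shrink $D$ into a collar of $\partial S$ on which $f$ is the identity. Then $f^m(\Gamma)$ is obtained from $\Gamma$ by replacing the cores of the bands by their images under $f^m$. These images are disjoint simple arcs, and we put them in minimal position with the cocores. The length of $f^m(\Gamma)$ is at most a constant multiple of one plus the total number of intersections. By Nielsen--Thurston theory, this number has exponential growth rate at most $\lambda(f)$ (see \cite{FLP}).
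\end{proof}

\subsection{The main inequality}
\begin{theo}\label{T:main}
For every mapping class $f$ of the colored surface $\Sigma$,
\[
\sr\rho(f)\le\lambda(f)^{Nb}.
\]
\end{theo}
\begin{proof}
Replacing $f$ by a power raises both sides to this power. If $n=0$, some power of the Nielsen--Thurston representative of $f$ has a fixed point. Blowing up this point gives a lift to $\Mod(S)$ with the same stretch factor. So in all cases we may assume that $f\in\Mod(S)$.

Let $U$ be a matrix representing $\rho(f)$. The map $A\mapsto UAU^{-1}$ on $\End(V)$ has spectral radius $\mu_{\max}/\mu_{\min}=(\sr\rho(f))^2$. By Lemma \ref{L:span}, we can choose a basis of $\End(V)$ made of operators $Z(\Gamma)$. By \eqref{E:equiv} and \eqref{E:form}, each matrix entry of the $m$th power of this map is a fixed linear combination of numbers $\ang{L\cup f^m(\Gamma)}$.

The graphs $f^m(\Gamma)$ all have the same type. So Proposition \ref{P:poly} and Lemma \ref{L:length} give
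\[
\limsup_{m\to\infty}|\ang{L\cup f^m(\Gamma)}|^{1/m}\le\lambda(f)^{2Nb}.
\]
Hence $(\sr\rho(f))^2\le\lambda(f)^{2Nb}$.
\end{proof}

When the image of $\rho$ is large, we can take $L$ to be empty. This halves the exponent.

\begin{theo}\label{T:half}
Let $n=0$. Suppose that the identity component $G$ of the Zariski closure of the image of $\rho$ acts irreducibly on $V$. Then every mapping class $f$ satisfies
\[
\sr\rho(f)\le\lambda(f)^{gN}.
\]
In particular, for the $SO(3)$ representations of a closed surface of genus $g\ge2$ at a prime $r\ge5$, and for any choice of the root of unity,
\[
\sr\rho(f)\le\lambda(f)^{g(r-1)}.
\]
\end{theo}
\begin{proof}
The standard surface $S$ is a disc with $g$ pairs of untwisted bands. The two bands of each pair cross once, and there is no other crossing. Take $L=\emptyset$. By Axiom \ref{A1}(2) and (3), each band carries a word of length at most $N$. So \eqref{E:J} has degree at most $2gN$.

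Let $v_0\in V$ and $v_0^*\in V^*$ be given by the empty handlebodies. They are non-zero, since their pairing is the invariant of $S^3$. As in the previous proof, assume that $f\in\Mod(S)$ and let $U$ represent $\rho(f)$. Consider the following two conditions on an element $x\in G$:
\begin{enumerate}
\item $xv_0$ has a non-zero component in the generalized eigenspaces of $U$ of modulus $\mu_{\min}$;
\item $v_0^*x^{-1}$ has a non-zero component in the generalized eigenspaces of the transpose of $U$ of modulus $\mu_{\max}$.
\end{enumerate}
Both are Zariski open, and both can be satisfied because $G$ acts irreducibly. Since $G$ is connected, they hold simultaneously for some $x=\rho(h)$ with $h\in\Mod(S)$. Put $v=xv_0$ and $v^*=v_0^*x^{-1}$.

Consider the linear form $\psi_m(A)=v^*(U^mAU^{-m}v)$ on $\End(V)$. Its norm is comparable to $\|v^*U^m\|\,\|U^{-m}v\|$, which has exponential growth rate $\mu_{\max}/\mu_{\min}$. On the other hand, $\psi_m(Z(\Gamma))$ is a fixed multiple of $\ang{h^{-1}f^m(\Gamma)}$. Applying $h^{-1}$ multiplies lengths by at most a constant. So Lemma \ref{L:span}, Proposition \ref{P:poly} and Lemma \ref{L:length} give $\mu_{\max}/\mu_{\min}\le\lambda(f)^{2gN}$.

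For the last statement, Larsen and Wang \cite{LW} proved that the unitary $SO(3)$ representation has dense image in the projective unitary group when $r\ge5$ is prime and $g\ge2$. So its image is Zariski dense in $PGL(V)$, and this property passes to Galois conjugates.
\end{proof}

\section{The Hodge length}\label{S:Hodge}
This section is independent of the previous ones. We give a bound which holds for all modular categories, with an exponent which is sharp but less explicit.

\subsection{Variations of Hodge structure}
Let $V$ be a finite dimensional complex vector space and let $X$ be a complex manifold. Give $X\times V$ the trivial connection $\nabla$. A \emph{polarized complex variation of Hodge structure of length at most $w$} is a smooth decomposition
\[
X\times V=E^0\oplus\cdots\oplus E^w
\]
with the following two properties. First, it is orthogonal for a constant Hermitian form $h$, and $(-1)^ph$ is positive definite on $E^p$. These positive forms define the \emph{Hodge norm} $\|\cdot\|_x$ at each $x\in X$. Second,
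\[
\nabla=D+\theta+\theta^*,
\]
where $D$ preserves the decomposition and the Hodge norm, $\theta$ is a $(1,0)$-form sending $E^p$ to $E^{p-1}$, and $\theta^*$ is its adjoint for the Hodge norm.

Flatness implies that $\theta$ is holomorphic for the holomorphic structure $D^{0,1}$. On a disc with coordinate $z$, write $\theta=\Theta\,dz$. Flatness also gives the curvature
\begin{equation}\label{E:curv}
R=[D_z,D_{\bar z}]=\Theta^*\Theta-\Theta\Theta^*.
\end{equation}
For a local non-vanishing holomorphic section $s$ we have
\begin{equation}\label{E:log}
\partial_z\partial_{\bar z}\log\|s\|^2\ge-\frac{\ang{Rs,s}}{\|s\|^2},
\end{equation}
with equality at any point where $D_zs=0$.

\subsection{A Schwarz lemma}
Estimates for $\theta$ of the following kind go back to Griffiths and Schmid, and to Simpson \cite{Si}. We need one whose constant does not depend on the rank. We get it by applying to operator norms a maximum principle for the Toda system, a method used by Dai and Li \cite{DL} for cyclic Higgs bundles.

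\begin{Prop}\label{P:Schwarz}
Consider a polarized complex variation of Hodge structure of length at most $w$ on the unit disc. For $1\le p\le w$, let $a_p(z)$ be the square of the operator norm of $\Theta:E^p\to E^{p-1}$. Then
\begin{equation}\label{E:ap}
a_p(z)\le\frac{p(w+1-p)}{(1-|z|^2)^2}.
\end{equation}
Moreover, for $v\in V$ and $0\le t<1$,
\begin{equation}\label{E:growth}
\|v\|_t\le\Big(\frac{1+t}{1-t}\Big)^{w/2}\|v\|_0.
\end{equation}
\end{Prop}
\begin{proof}
Put $a_0=a_{w+1}=0$. Fix $0<\varrho<1$, and on $|z|<\varrho$ put
\[
\beta=\frac{\varrho^2}{(\varrho^2-|z|^2)^2},\qquad b_p=p(w+1-p)\beta.
\]
Then $\partial_z\partial_{\bar z}\log\beta=2\beta$ and $2b_p-b_{p+1}-b_{p-1}=2\beta$. Let $M$ be the supremum of $a_p/b_p$ over $1\le p\le w$ and $|z|<\varrho$. We show that $M\le1$, and we may assume that $M>0$. The ratios tend to zero at the boundary, so $M$ is attained at some $p$ and $z_0$.

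Choose a local holomorphic section $s$ of $E^p$ such that, at $z_0$,
\[
\|s\|=1,\qquad \|\Theta s\|^2=a_p,\qquad D_zs=0.
\]
Put $u=\|\Theta s\|^2/\|s\|^2$. Since $u\le a_p$, with equality at $z_0$, the function $u/b_p$ has a local maximum at $z_0$. Hence $\partial_z\partial_{\bar z}\log u\le2\beta$ at $z_0$.

Let $s'=\Theta s/\|\Theta s\|$. At $z_0$ we have $\|\Theta^*s'\|\ge\ang{s',\Theta s}=\sqrt{a_p}$. So \eqref{E:curv} and \eqref{E:log} give, at $z_0$,
\begin{align*}
\partial_z\partial_{\bar z}\log u
&\ge\big(\|\Theta s\|^2-\|\Theta^*s\|^2\big)-\big(\|\Theta s'\|^2-\|\Theta^*s'\|^2\big)\\
&\ge2a_p-a_{p+1}-a_{p-1}\\
&\ge M(2b_p-b_{p+1}-b_{p-1})=2M\beta.
\end{align*}
Thus $M\le1$. Letting $\varrho$ tend to $1$ proves \eqref{E:ap}.

Now write $v=\sum v_p$ in the decomposition at the point $t$. As $\nabla v=0$, we have
\[
\Big|\frac{d}{dt}\log\|v\|_t\Big|=\frac{|\ang{(\Theta+\Theta^*)v,v}|}{\|v\|^2}\le\frac{2\sum_p\sqrt{a_p}\,\|v_p\|\,\|v_{p-1}\|}{\|v\|^2}.
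\]
Use \eqref{E:ap} and the inequality $2\sqrt{p(w+1-p)}\,xy\le px^2+(w+1-p)y^2$. The total coefficient of $\|v_p\|^2$ is then $p+(w-p)=w$. So the derivative is at most $w/(1-t^2)$, and integration gives \eqref{E:growth}.
\end{proof}

\subsection{The sharp inequality}
Let $\cat$ be any semisimple complex modular category, and let $\Sigma$ be a colored surface with $2g-2+n>0$. Godfard \cite{Go1,Go2} proved that the local system of conformal blocks of $\Sigma$ supports a polarized complex variation of Hodge structure. We pull it back to the Teichm\"uller space $X$ of $\Sigma$ with its marked points. This gives a variation on $X\times V$ with the following equivariance property: for each mapping class $f$, some matrix $U$ representing $\rho(f)$ satisfies
\begin{equation}\label{E:Hequiv}
\|Uv\|_{f(x)}=\|v\|_x\qquad\text{for all }v\in V\text{ and }x\in X.
\end{equation}

\begin{theo}\label{T:Hodge}
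If this variation has length at most $w$, then every mapping class $f$ satisfies
\[
\sr\rho(f)\le\lambda(f)^w.
\]
For each $w\ge1$, the exponent $w$ cannot be replaced by a smaller number.
\end{theo}
\begin{proof}
Let $d_T$ be the Teichm\"uller distance, that is, half the logarithm of the least quasiconformal dilatation. Any two points $x,y\in X$ are the images of $0$ and $t$ under a holomorphic Teichm\"uller disc, with $e^{2d_T(x,y)}=(1+t)/(1-t)$. So \eqref{E:growth} gives
\[
\|v\|_y\le e^{w\,d_T(x,y)}\|v\|_x.
\]
By \eqref{E:Hequiv}, the operator norms of $U^m$ and $U^{-m}$ at $x$ are at most $e^{w\,d_T(x,f^m(x))}$. By the theorem of Bers \cite{Be} on translation lengths, $d_T(x,f^m(x))/m$ tends to $\log\lambda(f)$. Hence $\mu_{\max}\le\lambda(f)^w$ and $\mu_{\min}^{-1}\le\lambda(f)^w$, which proves the inequality.

For sharpness, take the four-holed sphere with all points colored by the two dimensional representation of $\mathfrak{sl}_2$. Then $V$ has dimension two, so its variation can be taken of length at most one. By \cite{AMU}, there is a sequence of roots of unity along which these representations converge projectively to the homological representation in $PSL_2(\mathbb Z)$. For a pseudo-Anosov class $f$, it follows that $\sr\rho(f)$ tends to $\lambda(f)$. The $w$th Deligne power of the category gives the representation $V^{\otimes w}$. It carries a variation of length at most $w$, and $\sr\rho(f)^{\otimes w}$ tends to $\lambda(f)^w$.
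\end{proof}

\section{Relations with other bounds}\label{S:rel}
We compare our results with bounds for homological representations and with bounds coming from hyperbolic volume.

\subsection{Homological representations}
For $w=1$, the proof of Theorem \ref{T:Hodge} is the classical argument showing that eigenvalues on the homology of a finite cover are at most $\lambda(f)$ (see \cite{Mc}). Fried \cite{Fr} bounded eigenvalues on twisted homology by the entropy. Theorem \ref{T:main} is an analogue of this bound which needs no homological model for the representation.

Applying a universal invariant to the bands of a surface is a technique of Habiro \cite{Ha}. L\'opez-Neumann and van der Veen \cite{LV} used it, with the same integer $N$, to bound the genus of a knot. In Proposition \ref{P:poly} it controls the size of an invariant, where they control its degree.

\subsection{Turaev--Viro invariants}
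Let $\Sigma$ be closed of genus $g\ge2$, and let $M_f$ be the mapping torus of $f$. For odd $r$, let $\TV_r$ be the Turaev--Viro invariant at the root $e^{2\pi i/r}$, as in \cite{CY}.

\begin{Cor}\label{C:TV}
We have
\[
\limsup_{r\text{ odd}}\frac{2\pi}{r}\log\TV_r(M_f)\le8\pi g\log\lambda(f).
\]
Along prime values of $r$, the constant $8\pi g$ can be replaced by $4\pi g$.
\end{Cor}
\begin{proof}
The $SO(3)$ representation preserves a non-degenerate Hermitian form \cite{BHMV}. Let $U$ represent $\rho(f)$ and preserve this form. Up to a factor independent of $r$, the invariant $\TV_r(M_f)$ is $|\operatorname{tr}U|^2$ (see \cite{DKY}). Now $|\operatorname{tr}U|\le\dim V\cdot\sr\rho(f)$, and $\dim V$ is bounded by a polynomial in $r$. The result follows from Theorems \ref{T:main} and \ref{T:half}.
\end{proof}

The volume conjecture of Chen and Yang \cite{CY} predicts that this growth rate is $\Vol(M_f)$ for pseudo-Anosov $f$. Together with the inequality of \cite{KM}, it would give the constant $6\pi(g-1)$. For $g\ge4$, our unconditional constant along primes is smaller.

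\begin{rmq}
The exponent in Theorem \ref{T:main} must grow linearly with the level. Let $f$ be the monodromy of the figure-eight knot. The Turaev--Viro invariant of its complement is, up to a constant, the sum of $|\operatorname{tr}\rho(f)|^2$ over the colors of a marked point on the torus. By \cite{DKY}, its growth rate is the volume $2.0298\ldots$ of the complement. Since $\log\lambda(f)=0.9624\ldots$, for every large odd $r$ there is a color with
\[
\sr\rho(f)\ge\lambda(f)^{r/6}.
\]
Theorem \ref{T:main} gives the upper bound $\lambda(f)^{2(r-1)}$ for every color.
\end{rmq}

\end{document}
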